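\documentclass[12pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}
\newtheorem{Remark}[Defn]{Remark}
\newtheorem{Example}[Defn]{Example}
\newtheorem{Defn-Remark}[Defn]{Definition and Remark}

\newcommand{\mf}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbf{#1}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\chf}[1]{\mathbf{1}_{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ip}[2]{\left\langle #1, #2 \right\rangle}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\medskip\noindent}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\theenumi}{\alph{enumi}}

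\title[Free convolution of joint distributions]{Free convolution of joint distributions: atoms, factoriality, and fullness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the central decomposition of a free convolution in several variables. Let $\mu, \nu$ be bounded tracial states on the algebra of non-commutative polynomials, and let $t \geq 1$. Outside of explicit degenerate cases, the von Neumann algebra generated by $\mu^{\boxplus t} \boxplus \nu$ is
\[
W^\ast(\mu^{\boxplus t} \boxplus \nu) = N_d \oplus N_c,
\]
where $N_d$ is an explicit finite-dimensional algebra and $N_c$ is a full $\mathrm{II}_1$ factor without Cartan subalgebras. No regularity of $\mu$ or $\nu$ is assumed. This is a multivariate counterpart of the Lebesgue decomposition of a free convolution, and it applies to tracial free evolutions $\psi \boxplus \rho_t$ at every positive time. The proof goes through results about a single sum $x + y$ of free elements. Almost every point of its continuous spectrum carries exactly one eigenstate of the reduced free product. Moreover, the continuous part of $x + y$ generates a maximal abelian subalgebra of the corresponding corner of the free product, which is maximal amenable unless $x$ and $y$ both take only two values.
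\end{abstract}

\maketitle

\section{Introduction}

\noindent
In \cite{BV98,BB04,Bel08}, Bercovici, Voiculescu, and Belinschi determined the structure of a free convolution of probability measures on the line. If neither $\mu$ nor $\nu$ is a point mass, then $\mu \boxplus \nu$ consists of an absolutely continuous part and finitely many atoms, whose masses are the positive numbers among $\mu\{a\} + \nu\{b\} - 1$. The powers $\mu^{\boxplus t}$, $t > 1$, behave in the same way.

\br
Free convolution is also defined for joint distributions of non-commuting $d$-tuples. In this setting Belinschi and Nica \cite{BN09}, Anshelevich \cite{Ans10}, and Nica \cite{Nic09} studied the evolutions $\mu^{\boxplus t}$ and $\psi \boxplus \rho_t$, where $\set{\rho_t}$ is a free convolution semigroup. They obtained exact relations, such as the equation
\[
\Phi[\rho, \psi \boxplus \rho_t] = \mf{B}_t[\Phi[\rho, \psi]]
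\]
of \cite{Ans10}, in which a map $\Phi$ from the theory of two-state algebras intertwines the free evolution with the Belinschi--Nica semigroup. These are identities between formal power series, and they leave open the structure of the evolving states. A tracial joint distribution has no density, but it does have a decomposition into extreme traces, indexed by the center of the von Neumann algebra it generates. For $d = 1$ this decomposition is the measure itself. So in several variables, the first regularity question is to find this center.

\br
We answer this question for all bounded tracial $\mu, \nu$ and all $t \geq 1$. Apart from degenerate cases, chiefly the one where $\mu$ and $\nu$ live on parallel lines, Theorem~\ref{Thm:Main} states that
\[
W^\ast(\mu^{\boxplus t} \boxplus \nu) = (\text{finite-dimensional algebra}) \oplus (\text{full $\mathrm{II}_1$ factor}).
\]
The atoms are now irreducible tuples of matrices. Suitably normalized, their masses obey the one-variable rule
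\[
(\mu^{\boxplus t} \boxplus \nu)\{t \mb{a} + \mb{b}\} = t\, \mu\{\mb{a}\} + \nu\{\mb{b}\} - t.
\]
The continuous part, which for $d=1$ is a continuous mixture of extreme traces, becomes a \emph{single} extreme trace. The corresponding factor has no Cartan subalgebra, and is irreducible in the ambient free product factor.

\br
Several particular cases were known. If $\mu$ and $\nu$ live on complementary sets of coordinates, then $W^\ast(\mu \boxplus \nu)$ is the entire free product $W^\ast(\mu) \ast W^\ast(\nu)$. It was described by Dykema \cite{Dyk93} and Ueda \cite{Ued11}, and we use their description. In general the sums generate only a subalgebra of the free product, with no evident free decomposition of its own. If $\nu$ is a non-degenerate semicircular system, the free Fisher information is finite, and factoriality and fullness follow from the theorem of Dabrowski \cite{Dab10}. Distributions analytically close to a semicircular system generate free group factors \cite{GS14}, and some algebras arising from convolution powers were computed in \cite{AM22}.

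\br
Our approach is to study one linear combination $z = x + y$ of the generators, as an element of a free product $A \ast B$. We prove that for almost every $s$ in the continuous spectrum of $z$, the reduced free product has exactly one state in which $z$ equals $s$ (Theorem~\ref{Thm:Eigenstate}). This second state on the free product is built from the subordination functions. It follows that the continuous part of $z$ generates a maximal abelian subalgebra, and with more work, a maximal amenable one (Theorem~\ref{Thm:Single}). For the radial element of a free group factor, these two properties are theorems of Pytlik \cite{Pyt81} and of Cameron, Fang, Ravichandran, and White \cite{CFRW10}. For sums of semicircular elements, they are due to Boutonnet and Popa \cite{BP23}. Here the distributions of $x$ and $y$ are arbitrary. Finally, a second linear combination connects any two parts of the continuous spectrum of $z$, and this is what removes the center.

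\br
Several tools are borrowed. The factorization of the resolvent in Lemma~\ref{Lemma:Subordination} is a form of Haagerup's \cite{Haa97}. The representations $K_\lambda$ below play the role of the anisotropic principal series of Fig\`a-Talamanca and Steger \cite{FS94}. The use of central states on a boundary to prove maximal amenability comes from Boutonnet and Carderi \cite{BC15} and Ozawa \cite{Oza15}; for their relation to central sequences, compare \cite{DKP23}.

\br
Section~\ref{Section:Preliminaries} fixes the operator model and collects the results we quote. Section~\ref{Section:Eigenstates} classifies the eigenstates. Section~\ref{Section:Algebras} contains the two structure theorems, followed by the computations in the representations $K_\lambda$ on which they depend.

\section{Preliminaries}
\label{Section:Preliminaries}

\subsection{Distributions and atoms}
By a \emph{distribution} we always mean a bounded tracial state $\mu$ on $\mf{C}\langle x_1, \ldots, x_d \rangle$. Equivalently, it is the joint distribution of self-adjoint elements $X_1, \ldots, X_d$ of a von Neumann algebra with a faithful normal tracial state $\tau$. We write $W^\ast(\mu)$ for the von Neumann algebra they generate. It is a factor if and only if $\mu$ is an extreme tracial state.

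\br
The \emph{rank} of $\mu$ is the rank of its covariance matrix, that is, the dimension of the span of the $X_i$ modulo scalars. Point masses have rank zero. We call $\mu$ \emph{two-point} if $W^\ast(\mu) = \mf{C}^2$.

\br
An \emph{atom} of $\mu$ is the irreducible tuple $\mb{a}$ of $k \times k$ matrices, taken up to unitary equivalence, by which $(X_1, \ldots, X_d)$ acts in a direct summand $M_k(\mf{C})$ of $W^\ast(\mu)$. Its \emph{mass} $\mu\{\mb{a}\}$ is the trace of the unit of that summand, divided by $k^2$.

\subsection{Free products}
Throughout, $A$ and $B$ are von Neumann algebras with faithful normal tracial states, $(M, \tau)$ is their free product, and $\mc{A} \subset M$ is the $C^\ast$-algebra generated by $A$ and $B$. We write $\ip{v}{w} = \tau(w^\ast v)$, and $A^\circ, B^\circ$ for the subspaces of elements of trace zero. The space $L^2(M)$ is the orthogonal sum of $\mf{C}\Omega$, where $\Omega = 1$, and the completed alternating tensor products of $A^\circ$ and $B^\circ$. For a projection $q$, we put $q^\perp = 1 - q$. A $\mathrm{II}_1$ factor $N$ with separable predual is \emph{full} if $N' \cap N^{\mc{U}} = \mf{C}$, where $\mc{U}$ is a free ultrafilter on $\mf{N}$.

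\br
We will use three results on von Neumann algebras.

\br
\textbf{(F1)} (\cite{Dyk93}; Theorem~4.1 of \cite{Ued11}.) Suppose that $\dim A$ and $\dim B$ are at least $2$, and are not both equal to $2$. Then $M = M_d \oplus M_c$, where $M_c$ is a $\mathrm{II}_1$ factor and $M_d$ is finite-dimensional, possibly zero. The simple summands of $M_d$ correspond to the pairs of direct summands $M_k(\mf{C}) \subset A$ and $M_l(\mf{C}) \subset B$, with units of traces $k^2 \kappa_1$ and $l^2 \kappa_2$, for which $\kappa_1 + \kappa_2 > 1$. For such a pair $\min(k,l) = 1$. The summand is $M_{kl}(\mf{C})$, its unit has trace $(kl)^2 (\kappa_1 + \kappa_2 - 1)$, and $A, B$ act on it through the given summands.

\br
\textbf{(F2)} (Theorem~2.1 and Corollary~2.3 of \cite{Pop06}; here $M$ may be any tracial von Neumann algebra.) Let $M_0 \subset M$ and $Q \subset qMq$ be von Neumann subalgebras. Let $\langle M, M_0 \rangle$ be the commutant of the right action of $M_0$ on $L^2(M)$, with its canonical semifinite trace $\Tr$. Write $Q \prec M_0$ if $q \langle M, M_0 \rangle q$ contains a non-zero positive element of finite trace commuting with $Q$. If $Q \prec M_0$, some corner of $Q$ has a non-zero normal homomorphism into $M_0$. Otherwise, there is a net of unitaries $w_i \in Q$ with $\norm{E_{M_0}(v w_i v')}_2 \rightarrow 0$ for all $v, v' \in M$.

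\br
\textbf{(F3)} (\cite{Ioa15}; Theorem~A of \cite{Vae14}.) If $C \subset qMq$ is diffuse and amenable, then the algebra $Q$ generated by its normalizer in $qMq$ is amenable, or $Q \prec A$, or $Q \prec B$.

\subsection{Convolutions}
\label{Subsec:Convolutions}
For $t \geq 1$, the distribution $\mu^{\boxplus t} \boxplus \nu$ has the free cumulant generating function $t R^\mu + R^\nu$. It has the following model \cite{NS96}. Let $A = W^\ast(\mu)$, with generators $X_i$. Let $B = W^\ast(\nu) \oplus \mf{C}$, where the first summand has generators $Y_i$ and a unit $e$ of trace $1/t$. For $t = 1$ the second summand is omitted. In $(eMe, t\tau)$, the tuple $(t\, e X_i e)$ has distribution $\mu^{\boxplus t}$ and is free from $eBe$. Therefore
\begin{equation}
\label{Model}
Z_i = t\, e X_i e + Y_i, \qquad i = 1, \ldots, d,
\end{equation}
have the joint distribution $\mu^{\boxplus t} \boxplus \nu$.

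\br
In one variable, the results of \cite{BV98,BB04,Bel08} combine to give the following.

\br
\textbf{(F4)} Let $d = 1$. Suppose that $\mu$ is not a point mass, and that either $t > 1$ or $\nu$ is not a point mass. Then $\mu^{\boxplus t} \boxplus \nu$ has a non-zero absolutely continuous part and no singular continuous part. Each of its atoms has the form $t s_1 + s_2$, with mass $t \mu\{s_1\} + \nu\{s_2\} - t$.

\subsection{Subordination}
\label{Subsec:Subordination}
Let $A, B$ again be arbitrary. Fix a non-zero projection $e \in B$ and self-adjoint elements $x \in A$, $y \in eBe$, and put
\[
z = exe + y.
\]
Our standing assumption is that
\begin{equation}
\label{Standing}
x \notin \mf{C}, \qquad \text{and either } e \neq 1 \text{ or } y \notin \mf{C}.
\end{equation}
The main case is $e = 1$, $z = x + y$. Spectral projections $\chf{S}(z)$ and the resolvent $R(\zeta) = (\zeta e - z)^{-1}$ are taken in the corner determined by $e$. Let
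\[
m(S) = \tau(\chf{S}(z)), \qquad G(\zeta) = \tau(R(\zeta)), \qquad F = 1/G.
\]

\begin{Lemma}
\label{Lemma:Subordination}
There are analytic maps $\omega_1, \omega_2$ of the upper half-plane, with $\im \omega_j(\zeta) \geq \im \zeta$, such that
\begin{equation}
\label{Subordination}
G = \tau\bigl((\omega_1 - x)^{-1}\bigr) = \tau\bigl(e (\omega_2 - y)^{-1}\bigr), \qquad \omega_1 + \omega_2 = \zeta + F.
\end{equation}
Extend them to the lower half-plane by conjugation, and define functions of $\zeta$ by
\[
1 + a = F (\omega_1 - x)^{-1}, \qquad 1 + b = F e (\omega_2 - y)^{-1}, \qquad u = ba.
\]
Then $a \in A^\circ$, $b \in B^\circ$, and
\begin{equation}
\label{Norms}
\norm{a}_2^2 = \frac{\im \omega_2 - \im \zeta}{\im \omega_1}, \qquad \norm{b}_2^2 = \frac{\im \omega_1 - \im \zeta}{\im \omega_2},
\end{equation}
so that $\norm{u}_2 = \norm{a}_2 \norm{b}_2 < 1$. For vectors $\chi, v$ in any unital representation of $\mc{A}$,
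\begin{equation}
\label{Factorization}
(1 - u)(\omega_1 - x) \chi = (1 + b) v \quad \Longleftrightarrow \quad e \chi = \chi \ \text{ and } \ (\zeta - z) \chi = e v.
\end{equation}
\end{Lemma}

\begin{proof}
For $e = 1$, \eqref{Subordination} is the subordination theorem of \cite{Voi93,Bia98}. In general, apply that theorem to $x$ and $y + L e^\perp$, and let $L \rightarrow \infty$. By the Schur complement formula, the resolvent of $x + y + L e^\perp$ tends to $R(\zeta)$ in norm. Along a subsequence, $\omega_1$ converges locally uniformly to an analytic function or to $\infty$. The latter is impossible since $G \neq 0$. Then $\omega_2$ converges as well, and \eqref{Subordination} holds in the limit.

\br
By \eqref{Subordination}, $a$ and $b$ have trace zero. Taking imaginary parts in \eqref{Subordination} gives $\norm{1 + a}_2^2 = \im F / \im \omega_1$ and $\norm{1 + b}_2^2 = \im F / \im \omega_2$, and \eqref{Norms} follows. Finally, $1 - u = (1 + a) + (1 + b) - (1 + b)(1 + a)$, so
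\[
(1 - u)(\omega_1 - x) = F + (1 + b)(\zeta - \omega_2 - x) = F e^\perp + (1 + b)(\zeta - x - y).
\]
Since $1 + b$ is an invertible element of $eBe$, this implies \eqref{Factorization}.
\end{proof}

\begin{Remark}
In one variable, the functional $\Phi[\rho, \sigma]$ of \cite{Ans10} has the reciprocal Cauchy transform $\zeta - R^\rho(G_\sigma)/G_\sigma$. So if $e = 1$ and $x, y$ have distributions $\psi, \rho$, then $\omega_1$ is the reciprocal Cauchy transform of $\Phi[\rho, \psi \boxplus \rho] = \mf{B}_1[\Phi[\rho, \psi]]$. See also \cite{Len07,Nic09}.
\end{Remark}

\begin{Defn-Remark}
Suppose that $s \in \mf{R}$ and that both $\omega_j(s + i\eps)$ converge, as $\eps \downarrow 0$, to points of the open upper half-plane. Then $\omega_j, F, a, b, u$ have norm limits as $\zeta = s \pm i\eps \rightarrow s$. We denote these by the subscript $\lambda = s\pm$. Thus $a_{s-} = a_{s+}^\ast$ and $b_{s-} = b_{s+}^\ast$. The number $F_\lambda$ is not real, and \eqref{Subordination}--\eqref{Factorization} remain true with $\zeta = s$. In particular,
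\[
\norm{u_\lambda}_2 = 1.
\]
We call such a point $s$ \emph{regular} if in addition $u_{s+} \neq u_{s-}$. The regular points form a Borel set $U$. Put
\[
p = \chf{U}(z), \qquad D = W^\ast(z) p \simeq L^\infty(U, m).
\]
\end{Defn-Remark}

\noindent
We will twice use the uniqueness theorem of F.~and M.~Riesz: an analytic function from the upper half-plane to the open unit disk can have the vertical limit $1$ only on a set of Lebesgue measure zero.

\begin{Lemma}
\label{Lemma:Regular}
On $U$, the measure $m$ is non-zero and equivalent to Lebesgue measure. The projection $e - p$ is the sum of the eigenprojections of $z$. Each of these is dominated by an eigenprojection of $x$ and by an eigenprojection of $y$.
\end{Lemma}

\begin{proof}
At a point of $U$, $G$ has a finite non-real limit. So $U$ contains no atoms of $m$, and the density of $m$ is positive almost everywhere on $U$.

\br
Conversely, at almost every $s$ where the density is positive, $\omega_1, \omega_2, F$ have finite limits, and $\im \omega_1 + \im \omega_2 = \im F > 0$ in the limit. If the limit of $\omega_2$ were real, \eqref{Norms} would give $a_{s+} = 0$, and $x$ would be a scalar. If the limit of $\omega_1$ were real, it would give $b_{s+} = 0$, so that $e = 1$ and $y$ is a scalar. Both are excluded by \eqref{Standing}. Moreover, the function $\ip{u(\zeta)}{u(\bar\zeta)} = \tau(a^2) \tau(b^2)$ is analytic and of modulus less than one, so $u_{s+} \neq u_{s-}$ almost everywhere. With (F4), this proves the first two statements.

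\br
By (F4) again, if $s$ is an atom of $m$, then $s = s_1 + s_2$, where the projections $q_1 = \chf{\{s_1\}}(x)$ and $q_2 = e \chf{\{s_2\}}(y)$ satisfy
\[
m(\{s\}) = \tau(q_1) + \tau(q_2) - 1 \leq \tau(q_1 \wedge q_2).
\]
Since $q_1 \wedge q_2 \leq \chf{\{s\}}(z)$, these two projections are equal.
\end{proof}

\section{Eigenstates of a free sum}
\label{Section:Eigenstates}

\begin{Defn-Remark}
A projection $P$, in a $C^\ast$-algebra containing a unital homomorphic image of $\mc{A}$, is a \emph{splitting} if
\[
P \alpha P = \tau(\alpha) P, \qquad P^\perp \beta P^\perp = \tau(\beta) P^\perp \qquad (\alpha \in A, \ \beta \in B).
\]
On $L^2(M)$, let $P_A$ be the projection onto the closed span of the reduced words which begin with a letter from $B^\circ$, and let $P_B$ be the sum of $P_A$ and the projection onto $\mf{C}\Omega$. Both are splittings. The first commutes with the right action of $A$, and the second with the right action of $B$.

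\br
Let $\mc{T}$ be the universal $C^\ast$-algebra generated by $\mc{A}$ and a splitting $P$. By the example just given, $\mc{A} \subset \mc{T}$. We use the same letters for elements of $\mc{T}$ and for their images.

\br
Let $\mc{T}$ act on a Hilbert space $\mc{H}$. Then $A^\circ$ maps $P\mc{H}$ into $P^\perp \mc{H}$, and $B^\circ$ maps $P^\perp \mc{H}$ into $P\mc{H}$. The multiplication maps
\begin{equation}
\label{Isometries}
A \otimes P\mc{H} \rightarrow \mc{H}, \qquad B \otimes P^\perp \mc{H} \rightarrow \mc{H}
\end{equation}
preserve inner products. Let $W_n = \Span (B^\circ A^\circ)^n \subset \mc{A}$, with $W_0 = \mf{C}$. As an inner product space, $W_n = W_1^{\otimes n}$. By iterating \eqref{Isometries}, we see that $W_n$ preserves $P\mc{H}$, and that
\begin{equation}
\label{Inner}
\ip{\alpha h \xi}{\alpha' h' \xi'} = \ip{\alpha}{\alpha'} \ip{h}{h'} \ip{\xi}{\xi'}
\end{equation}
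for $\alpha, \alpha' \in A$, $h, h' \in W_n$, and $\xi, \xi' \in P\mc{H}$.

\br
In particular, an element $u = ba$ with $a \in A^\circ$, $b \in B^\circ$ is triangular: $P^\perp u P = 0$. Each of the operators
\begin{equation}
\label{Triangular}
PuP = baP, \qquad (P^\perp u P^\perp)^\ast = a^\ast b^\ast P^\perp
\end{equation}
is $\norm{u}_2$ times an isometry, of $P\mc{H}$ and of $P^\perp \mc{H}$ respectively. So $1 - u$ is invertible if $\norm{u}_2 < 1$. If $\norm{u}_2 = 1$, we call $\xi$ a \emph{$u$-vector} when $\xi \in P\mc{H}$ and $u \xi = \xi$. One may picture it as the infinite word $baba \ldots$.
\end{Defn-Remark}

\begin{Lemma}
\label{Lemma:Fixed}
Let $\xi$ be a unit $u$-vector, and let $K(\xi)$ be the closed span of $\bigcup_n A W_n \xi$.
\begin{enumerate}
\item
$K(\xi)$ is invariant under $\mc{T}$, and $\bigcup_n W_n \xi$ is dense in $P K(\xi)$. Up to unitary equivalence, the representation on $K(\xi)$ together with the vector $\xi$ depends only on $u$.
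\item
If $\xi'$ is a $u'$-vector and $u' \neq u$, then $K(\xi') \perp K(\xi)$. The only $u$-vectors in $K(\xi)$ are the multiples of $\xi$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $h \xi = h u \xi$, the spaces $\Span A W_n \xi$ increase with $n$. They are invariant under $A$ and $P$, with $P \alpha h \xi = \tau(\alpha) h \xi$. Their union is also the union of the $B$-invariant spaces $\Span B A^\circ W_n \xi$. If $\xi'$ is another unit $u$-vector, then by \eqref{Inner} the map $\alpha h \xi \mapsto \alpha h \xi'$ is well defined and unitary. It intertwines $A$, $P$, and $B$. This proves (a).

\br
For (b), equation~\eqref{Inner} shows that $K(\xi') \perp K(\xi)$ as soon as $\xi' \perp \xi$. This gives the second statement. It also gives the first, since $\ip{\xi}{\xi'} = \ip{u}{u'} \ip{\xi}{\xi'}$ and $\ip{u}{u'} \neq 1$.
\end{proof}

\begin{Lemma}
\label{Lemma:Eigenvectors}
Let $s \in U$, and let $\mc{T}$ act on $\mc{H}$. The solutions $\eta \in e\mc{H}$ of $z \eta = s \eta$ are exactly the vectors
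\[
\eta = (1 + a_{s+}) \xi_+ + (1 + a_{s-}) \xi_-,
\]
where $\xi_\pm$ is a $u_{s\pm}$-vector.
\end{Lemma}

\begin{proof}
Take $v = 0$ in \eqref{Factorization}. For either choice of $\lambda = s\pm$, we find that $\eta$ is a solution if and only if $(1 + a_\lambda)^{-1} \eta$ is fixed by $u_\lambda$. So the vectors above are solutions.

\br
Conversely, let $\eta$ be a solution, and omit the subscript $s+$. By triangularity, $k = P^\perp (1 + a)^{-1} \eta$ is fixed by the contraction $P^\perp u P^\perp$. It is therefore fixed by the adjoint, so $a^\ast b^\ast k = k$. Hence $\xi = b^\ast k$ is a $u_{s-}$-vector, and $a^\ast \xi = k$. Now
\[
(1 + a)^{-1} (1 + a^\ast) = \bar{F}/F + \gamma (1 + a^\ast), \qquad \gamma = (\omega_1 - \bar\omega_1)/F \neq 0,
\]
so that $P^\perp (1 + a)^{-1} (1 + a^\ast) \xi = \gamma k$. Put
\[
\xi_- = \xi/\gamma, \qquad \xi_+ = (1 + a)^{-1} \bigl(\eta - (1 + a^\ast) \xi_-\bigr).
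\]
Then $P^\perp \xi_+ = 0$. Also $u \xi_+ = \xi_+$, because the vector in parentheses is a solution.
\end{proof}

\noindent
A state $\sigma$ on $\mc{A}$ or on $\mc{T}$ is an \emph{$s$-eigenstate} if $\sigma(e) = 1$ and $\sigma((z - se)^2) = 0$.

\begin{Thm}
\label{Thm:Eigenstate}
Let $s \in U$.
\begin{enumerate}
\item
For $\lambda = s\pm$, some representation of $\mc{T}$ contains a unit $u_\lambda$-vector $\xi_\lambda$. Put
\[
K_\lambda = K(\xi_\lambda), \qquad c_s = \norm{1 + a_\lambda}_2^{-1}, \qquad \eta_\lambda = c_s (1 + a_\lambda) \xi_\lambda,
\]
and let $\phi_\lambda$ be the vector state of $\eta_\lambda$. The $s$-eigenstates of $\mc{T}$ are the convex combinations of $\phi_{s+}$ and $\phi_{s-}$.
\item
The algebra $\mc{A}$ has exactly one $s$-eigenstate, namely
\[
\phi_s(w) = \lim_{\eps \downarrow 0} \frac{\tau\bigl(w \abs{R(s + i\eps)}^2\bigr)}{\tau\bigl(\abs{R(s + i\eps)}^2\bigr)}.
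\]
\end{enumerate}
\end{Thm}

\begin{proof}
Let $\mc{T}$ act on $L^2(M)$ with $P = P_B$, and let $\zeta = s \pm i\eps$. By \eqref{Factorization},
\[
(1 - u)(\omega_1 - x) R(\zeta) \Omega = (1 + b) \Omega \in P L^2(M).
\]
Applying $P^\perp$ and using \eqref{Triangular}, we obtain $P^\perp (\omega_1 - x) R(\zeta) \Omega = 0$. Also,
\[
\norm{R(\zeta) \Omega}^2 = \abs{\im G(\zeta)}/\eps \rightarrow \infty, \qquad \norm{(z - s) R(\zeta)} \leq 1.
\]
So every weak-$\ast$ cluster point of the normalized vector states of $R(\zeta)\Omega$ is an $s$-eigenstate, whose GNS vector $\eta$ satisfies $P^\perp (1 + a_\lambda)^{-1} \eta = 0$. Then $(1 + a_\lambda)^{-1} \eta$ is a non-zero $u_\lambda$-vector. By Lemma~\ref{Lemma:Fixed}(a), the cluster point is unique and equals $\phi_\lambda$.

\br
For an arbitrary $s$-eigenstate of $\mc{T}$, decompose its GNS vector by Lemma~\ref{Lemma:Eigenvectors}. Since $u_{s+} \neq u_{s-}$, the two terms lie in orthogonal invariant subspaces. Part (a) follows.

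\br
Since $\tau$ is a trace and $R(\zeta)$ is normal, both $\phi_{s+}$ and $\phi_{s-}$ are given on $\mc{A}$ by the limit in (b). Every $s$-eigenstate of $\mc{A}$ extends to a state of $\mc{T}$, so (b) follows from (a).
\end{proof}

\noindent
Note that $P \eta_\lambda = c_s \xi_\lambda$ and $0 < c_s \leq 1$. The functions $s \mapsto \phi_{s\pm}(T)$ are Borel, as pointwise limits of continuous functions. By a monotone class argument, so are the analogous expressions containing a bounded Borel function of $z$.

\begin{Defn}
Let $D \subset Q \subset pMp$ be a von Neumann algebra, and let $\mc{C}$ be a $C^\ast$-algebra containing $M$ unitally. A positive functional $\Psi$ on $\mc{C}$ is \emph{$Q$-central} if it is normal on $M$, vanishes at $p^\perp$, and satisfies $\Psi(wT) = \Psi(Tw)$ for all $w \in Q$, $T \in \mc{C}$. In this case $m_\Psi(S) = \Psi(\chf{S}(z))$ is a measure on $U$, absolutely continuous with respect to $m$.
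\end{Defn}

\begin{Lemma}
\label{Lemma:Central}
Let $\Psi$ be $D$-central. For $w \in \mc{A}$ and a Borel set $S$,
\begin{align}
\label{Disintegration}
\Psi(w) &= \int \phi_s(w) \,dm_\Psi(s), \\
\label{Spectral}
\Psi(w^\ast \chf{S}(z) w) &= \int \norm{\chf{S}(z) w \eta_{s\pm}}^2 \,dm_\Psi(s),
\end{align}
where the last spectral projection is taken in $K_{s\pm}$, and the integrand does not depend on the sign. If $\mc{C}$ contains a splitting, then for self-adjoint $T \in \mc{T}$,
\begin{equation}
\label{Min-max}
\int \min_\pm \phi_{s\pm}(T) \,dm_\Psi(s) \leq \Psi(T) \leq \int \max_\pm \phi_{s\pm}(T) \,dm_\Psi(s).
\end{equation}
\end{Lemma}

\begin{proof}
Put $q_S = \chf{S \cap U}(z)$. For self-adjoint $T \in \mc{C}$, the set function $S \mapsto \Psi(T q_S) = \Psi(q_S T q_S)$ is additive and dominated by $\norm{T} m_\Psi$. So it is a signed measure, of total mass $\Psi(T)$. By the differentiation theorem for measures, its density at $m_\Psi$-almost every $s$ is
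\[
\lim_{\delta \downarrow 0} \Psi(q_I T q_I)/\Psi(q_I), \qquad I = (s - \delta, s + \delta).
\]
Every cluster point of the states $\Psi(q_I \cdot q_I)/\Psi(q_I)$ restricts to an $s$-eigenstate. Theorem~\ref{Thm:Eigenstate} now gives \eqref{Disintegration} and \eqref{Min-max}. Both sides of \eqref{Spectral} are finite measures in $S$, and by \eqref{Disintegration} they agree on continuous functions.
\end{proof}

\noindent
For $w \in M$, let $\widehat{w} \in L^\infty(U, m)$ be the conditional expectation of $pwp$ onto $D$. Taking $\Psi = \tau(q_S \,\cdot\,)$ in \eqref{Disintegration}, we see that $\widehat{w}(s) = \phi_s(w)$ almost everywhere if $w \in \mc{A}$. Hence, by normality, every $D$-central $\Psi$ satisfies
\begin{equation}
\label{Expectation}
\Psi(w) = \int \widehat{w} \,dm_\Psi \qquad (w \in M).
\end{equation}

\section{The algebras $W^\ast(z)$ and $W^\ast(\mu^{\boxplus t} \boxplus \nu)$}
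\label{Section:Algebras}

\subsection{Properties of $W^\ast(z)$}

\begin{Thm}
\label{Thm:Single}
Let $z = exe + y$ satisfy \eqref{Standing}, let $p$ be the projection onto its continuous spectrum, and let $D = W^\ast(z) p$.
\begin{enumerate}
\item
$D$ is maximal abelian in $pMp$.
\item
Let $z' = ex'e + y'$, with $x' \in A$ and $y' \in eBe$ self-adjoint. Suppose that $pz'p$ commutes with a projection in $D$ other than $0$ and $p$. If $e = 1$, then $x' \in \Span(1, x)$ and $y' \in \Span(1, y)$. If $e \neq 1$, then $z' \in \Span(e, z)$.
\item
Let $D \subset Q \subset pMp$ be a $\mathrm{II}_1$ factor. A $C^\ast$-algebra containing $M$ and a splitting has no non-zero $Q$-central functional.
\item
$D$ is maximal amenable in $pMp$, unless $e = 1$ and the spectra of $x$ and $y$ both consist of two points.
\end{enumerate}
\end{Thm}

\begin{proof}[Proof of part (a)]
Let $h \in pMp$ be positive and commute with $D$. The functionals $\tau(h \,\cdot\,)$ and $\tau(E_D(h) \,\cdot\,)$ on $M$ are $D$-central and have the same measure $m_\Psi$. By \eqref{Expectation} they coincide, so $h \in D$.
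\end{proof}

\noindent
The remaining parts are proved in Section~\ref{Subsec:Boundary}.

\begin{Example}
Let $g_1, \ldots, g_n$, $n \geq 2$, be free generators of $\mf{F}_n$, and let $\theta_1, \ldots, \theta_n$ be non-zero real numbers. The sum $\sum_j \theta_j (g_j + g_j^{-1})$ has no atoms, so it generates a maximal amenable subalgebra of $L(\mf{F}_n)$. For equal weights this is the theorem of \cite{CFRW10}. The exception in part (d) is necessary: in that case $p W^\ast(x,y) p$ is the continuous part of the algebra of two free projections, which is of type $\mathrm{I}_2$.
\end{Example}

\subsection{Properties of $W^\ast(\mu^{\boxplus t} \boxplus \nu)$}

\begin{Thm}
\label{Thm:Main}
Let $\mu, \nu$ be distributions and $t \geq 1$. Assume that $\mu$ is not a point mass, and that $\mu^{\boxplus t} \boxplus \nu$ has rank at least two. If $t = 1$, assume also that $\nu$ is not a point mass, and that $\mu, \nu$ are not both two-point. Then
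\[
W^\ast(\mu^{\boxplus t} \boxplus \nu) = N_d \oplus N_c,
\]
with the following properties.
\begin{enumerate}
\item
$N_d$ is finite-dimensional. The atoms of $\mu^{\boxplus t} \boxplus \nu$ correspond bijectively to the pairs of atoms $\mb{a}$ of $\mu$ and $\mb{b}$ of $\nu$ for which
\[
t\, \mu\{\mb{a}\} + \nu\{\mb{b}\} - t > 0.
\]
One of $\mb{a}, \mb{b}$ is then a tuple of scalars, the atom is $t \mb{a} + \mb{b}$, and its mass is the number above.
\item
$N_c$ is a full $\mathrm{II}_1$ factor. More strongly, in the model \eqref{Model} its unit is $f = e 1_{M_c}$, and
\[
N_c' \cap (fMf)^{\mc{U}} = \mf{C} f.
\]
\item
$N_c$ has no diffuse amenable regular subalgebra, and in particular no Cartan subalgebra.
\end{enumerate}
\end{Thm}

\begin{proof}
We use the model \eqref{Model}, and put $N = W^\ast(Z_1, \ldots, Z_d) \subset eMe$. The hypotheses of (F1) hold. Indeed, if $t > 1$ and $\dim A = \dim B = 2$, then $\mu$ is two-point and $\nu$ is a point mass, so the rank is one.

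\br
For $\mb{c} \in \mf{R}^d$, put
\[
x_{\mb{c}} = t \sum_i c_i X_i, \qquad y_{\mb{c}} = \sum_i c_i Y_i, \qquad z_{\mb{c}} = e x_{\mb{c}} e + y_{\mb{c}} \in N.
\]
Call $\mb{c}$ \emph{generic} if \eqref{Standing} holds for these elements. This is so outside the union of two proper subspaces. For generic $\mb{c}$, we have the objects $p_{\mb{c}}$ and $D_{\mb{c}}$ of Section~\ref{Subsec:Subordination}.

\br
\emph{The relative commutant.} We first show that
\begin{equation}
\label{Irreducible}
N' \cap eMe = (M' \cap M) e.
\end{equation}
Suppose that $t = 1$ and that $\mu, \nu$ both have rank one. Since their convolution has rank two, the span of $1, Z_1, \ldots, Z_d$ contains all $X_i$ and $Y_i$. So $N = M$, and \eqref{Irreducible} holds. In all the other cases, the rank assumption implies that for each generic $\mb{c}$, the conclusion of Theorem~\ref{Thm:Single}(b) fails for $z = z_{\mb{c}}$ and some $z' = Z_i$.

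\br
Let $q \in N' \cap eMe$ be a projection, and let $\mb{c}$ be generic. By Theorem~\ref{Thm:Single}(a), $q p_{\mb{c}} \in D_{\mb{c}}$. This projection commutes with all $p_{\mb{c}} Z_i p_{\mb{c}}$, so by part (b) of that theorem it equals $0$ or $p_{\mb{c}}$. The space $\mf{R}^d$ is not a finite union of proper subspaces. So after possibly replacing $q$ by $e - q$, we have $q p_{\mb{c}} = 0$ for a set of generic vectors $\mb{c}$ which spans $\mf{R}^d$.

\br
For each such $\mb{c}$, Lemma~\ref{Lemma:Regular} expresses $q$ as the sum of the projections $q \chf{\{s\}}(z_{\mb{c}})$, each of which lies under eigenprojections of $x_{\mb{c}}$ and $y_{\mb{c}}$. Therefore $q$ commutes with $x_{\mb{c}}$ and $y_{\mb{c}}$, and hence with all $X_i$ and $Y_i$. It also commutes with $e$. So $q$ is central in $M$, which proves \eqref{Irreducible}.

\br
\emph{The decomposition.} Put $f = e 1_{M_c}$ and $N_c = Nf$. Fix a generic $\mb{c}$, and drop it from the notation. On $eM_d$, the element $z$ has only eigenvalues, so $0 \neq p \leq f$. By \eqref{Irreducible},
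\begin{equation}
\label{Irreducible-c}
N_c' \cap fMf = \mf{C} f.
\end{equation}
So $N_c$ is a factor. It contains the diffuse algebra $D$, and is therefore of type $\mathrm{II}_1$.

\br
By (F1), the simple summands of $eM_d$ correspond to the pairs $(\mb{a}, \mb{b})$ with $\mu\{\mb{a}\} + \nu\{\mb{b}\}/t > 1$. On such a summand, $(Z_i)$ acts as the irreducible tuple $t\mb{a} + \mb{b}$.

\br
Different pairs give inequivalent tuples. Indeed, the masses of the atoms of a distribution add up to at most one. So two different pairs must share one member, and the mass of that member must exceed $1/2$. It is then a tuple of scalars, while the other two members are inequivalent.

\br
Thus the representations of $N$ on $f$ and on the simple summands of $eM_d$ are pairwise disjoint factor representations. It follows that $N = eM_d \oplus N_c$. Since the trace on $eMe$ is $t\tau$, the masses are as stated in (a).

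\br
\emph{Fullness.} The $\mathrm{II}_1$ factor $Q = pNp$ contains $D$. Suppose that $v \in N_c' \cap (fMf)^{\mc{U}}$ is non-zero and has trace zero. By \eqref{Irreducible-c}, its conditional expectation onto $fMf$ is zero. Since $N_c$ is a factor, $vp \neq 0$. So $vp$ is represented by a bounded sequence $v_n \in pMp$ which, along $\mc{U}$, tends weakly to zero in $L^2(M)$ and asymptotically commutes with $Q$. On $\mc{C} = C^\ast(M, P_B)$, define
\[
\Psi(T) = \lim_{\mc{U}} \ip{T v_n}{v_n}.
\]
This functional is non-zero and vanishes at $p^\perp$. On $M$ it is dominated by a multiple of $\tau$, and so is normal.

\br
Write $w^r$ for right multiplication by $w$. We claim that
\[
\lim_{\mc{U}} \ip{[T, w^r] v_n}{v_n} = 0 \qquad (T \in \mc{C}, \ w \in M).
\]
If $w$ is in the algebra generated by $A$ and $B$, then $[P_B, w^r]$ has finite rank, because $P_B - P_A$ has rank one. So $[T, w^r]$ is compact, and the claim holds. For general $w$, the absolute value of the limit is at most $2 \norm{T} \norm{w}_2 \sup_n \norm{v_n}^2$, and the claim follows by approximation. Consequently, for $w \in Q$,
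\[
\Psi(Tw) = \lim_{\mc{U}} \ip{T w^r v_n}{v_n} = \lim_{\mc{U}} \ip{T v_n}{v_n w^\ast} = \lim_{\mc{U}} \ip{T v_n}{w^\ast v_n} = \Psi(wT).
\]
This contradicts Theorem~\ref{Thm:Single}(c), and proves (b).

\br
\emph{Regular subalgebras.} A full $\mathrm{II}_1$ factor is not amenable. So if (c) fails, (F3) gives $N_c \prec A$ or $N_c \prec B$. In the first case, let $T \in f \langle M, A \rangle f$ be a non-zero positive element of finite trace commuting with $N_c$. Since $N_c$ is a factor, $Tp \neq 0$. Then $\Tr(Tp \,\cdot\,)$ is a non-zero $Q$-central functional on $\langle M, A \rangle$. This algebra contains the splitting $P_A$, again contradicting Theorem~\ref{Thm:Single}(c). In the second case, use $P_B$.
\end{proof}

\begin{Cor}
Let $\psi$ be a distribution, and let $\set{\rho_t}$ be a free convolution semigroup of distributions. Suppose that $\rho_1$ is not a point mass, and that $\psi \boxplus \rho_1$ has rank at least two. Then for every $t > 0$, $W^\ast(\psi \boxplus \rho_t)$ is the direct sum of a finite-dimensional algebra and a full $\mathrm{II}_1$ factor without Cartan subalgebras. For all large $t$, $\psi \boxplus \rho_t$ is an extreme tracial state.
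\end{Cor}

\begin{proof}
The rank of $\psi \boxplus \rho_t$ does not depend on $t > 0$, so the theorem applies to $\rho_{t/2}^{\boxplus 2} \boxplus \psi$. For $t > 1$ it also applies to $\rho_1^{\boxplus t} \boxplus \psi$. An atom then requires $t (1 - \rho_1\{\mb{a}\}) < 1$, while $\sup_{\mb{a}} \rho_1\{\mb{a}\} < 1$.
\end{proof}

\begin{Example}
Let $\mu$ and $\nu$ be the uniform measures on the vertices of any two triangles in the plane, regarded as distributions of commuting pairs. Then $W^\ast(\mu \boxplus \nu)$ is a full $\mathrm{II}_1$ factor. For $1 < t < 3/2$, $W^\ast(\mu^{\boxplus t})$ is the direct sum of $\mf{C}^3$ and such a factor, and for $t \geq 3/2$ only the factor remains.
\end{Example}

\begin{Remark}[The hypotheses]
None of the excluded cases can be admitted in Theorem~\ref{Thm:Main}. In rank at most one, the algebra is commutative. Convolution with a point mass does not change the algebra. If $t = 1$ and both distributions are two-point, then $M$ is of type $\mathrm{I}$. The isomorphism class of $N_c$ depends on the data: by placing $\mu$ and $\nu$ on complementary coordinates, one can embed any finitely generated tracial von Neumann algebra in it.

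\br
The papers \cite{BN09,Ans10} also allow non-tracial states, and $\mf{B}_t[\mu]$ is in general not tracial. We make no claim about such states. Traciality already enters our argument in the equality of $\phi_{s+}$ and $\phi_{s-}$ on $\mc{A}$.
\end{Remark}

\subsection{Boundary representations}
\label{Subsec:Boundary}
We return to a single element $z = exe + y$.

\begin{proof}[Proof of Theorem~\ref{Thm:Single}(b)]
By assumption, $U$ is the disjoint union of sets $S, S'$ of positive measure with $\chf{S'}(z) z' \chf{S}(z) = 0$. Apply \eqref{Spectral} to $\Psi = \tau(\chf{S}(z) \,\cdot\,)$. We obtain a point $r \in S$ such that the spectral measure of $z$ at the vector $z' \eta_{r+}$ vanishes on $S'$.

\br
We work in $K_{r+}$. Write $a_0, b_0, u_0, \xi$ for the objects with the subscript $r+$, and put
\[
\xi' = a_0 \xi, \qquad \eta = \xi + \xi' = (1 + a_0) \xi = (1 + b_0) \xi', \qquad v = x' \eta + y' \eta.
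\]
The vectors $\xi, \xi'$ are non-zero and orthogonal, $e\eta = \eta$, $z \eta = r \eta$, and $ev = z' \eta$. The space
\[
\mc{V} = \Span B A^\circ \xi = A^\circ \xi \oplus W_1 \xi
\]
is $B$-invariant, and contains $A\xi$ and $v$. By \eqref{Isometries}, it is isomorphic to $B \otimes A^\circ$.

\br
For almost every $s \in S'$,
\begin{equation}
\label{Good-s}
\lim_{\eps \downarrow 0} \eps \norm{R(s + i\eps) v}^2 = 0, \qquad \ip{u_{s+}}{u_{r+}} \neq 1, \qquad \ip{u_{s+}}{u_{r-}} \neq 1.
\end{equation}
The first relation is Fatou's theorem for the Poisson integral of the spectral measure. The other two follow from the Riesz uniqueness theorem. We claim that for each such $s$, there is a vector $\chi$ with
\begin{equation}
\label{Local-solution}
\chi \in A \xi, \qquad e \chi = \chi, \qquad (s - z) \chi = z' \eta.
\end{equation}

\br
To prove the claim, evaluate $a, b, u, \omega_1$ at $\zeta = s + i\eps$ for small $\eps \geq 0$, where $\eps = 0$ stands for $s+$. For $\alpha_1 \in A^\circ$, the splitting relations give
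\[
P^\perp (1 - u) \alpha_1 \xi = \bigl(\alpha_1 - \tau(a \alpha_1) \tau(b b_0)\, a_0\bigr) \xi.
\]
As a map of $\alpha_1$, this is a rank-one perturbation of the identity. It is invertible, because $\tau(a a_0) \tau(b b_0) = \ip{u}{u_{r-}} \neq 1$. Since $P^\perp (1 + b) v \in A^\circ \xi$, we can therefore choose $\alpha_1$ so that
\[
(1 + b) v = (1 - u) \alpha_1 \xi + h_1 \xi, \qquad h_1 \in W_1.
\]
By \eqref{Good-s}, $\ip{u_0 - u}{u} \neq 0$ for small $\eps$. So $h_1 = \gamma (u_0 - u) + h$ with $\gamma \in \mf{C}$ and $h \perp u$. As $(u_0 - u) \xi = (1 - u) \xi$, the element $\alpha = \alpha_1 + \gamma$ of $A$ satisfies
\begin{equation}
\label{Reduction}
(1 + b) v = (1 - u) \alpha \xi + h \xi, \qquad h \in W_1, \quad h \perp u.
\end{equation}
By construction, $\alpha$ and $h$ depend continuously on $\eps \geq 0$.

\br
For $\eps > 0$, the operator $1 - u$ is invertible, so \eqref{Factorization} and \eqref{Reduction} give
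\[
(\omega_1 - x) R(\zeta) v - \alpha \xi = \sum_{n \geq 0} u^n h \xi.
\]
Since $h \perp u$, the terms of this series are orthogonal by \eqref{Inner}. Therefore
\[
\norm{h}_2^2 = \bigl(1 - \norm{u}_2^2\bigr) \norm{(\omega_1 - x) R(\zeta) v - \alpha \xi}^2.
\]
By \eqref{Norms}, $1 - \norm{u}_2^2 = O(\eps)$, and by \eqref{Good-s} the right-hand side tends to zero. So $h = 0$ at $\eps = 0$. Now \eqref{Reduction} and \eqref{Factorization} show that $\chi = (\omega_1 - x)^{-1} \alpha \xi$ satisfies \eqref{Local-solution}.

\br
It remains to solve \eqref{Local-solution}. For $\alpha \in A$, let $[\alpha]$ be its class in $A/\Span(1, a_0)$. The quotient $\mc{V}/B\xi'$ is identified with $B \otimes (A/\Span(1, a_0))$ by the map $\beta \alpha \xi \mapsto \beta \otimes [\alpha]$. The plane $L = \Span(\xi, \xi')$ lies in $B\xi'$. Since $(1 + a_0)^{-1} \in \Span(1, x)$,
\begin{equation}
\label{Affine}
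[x'(1 + a_0)] = 0 \quad \Longrightarrow \quad x' \in \Span(1, x) \ \text{ and } \ x' \eta \in L.
\end{equation}
From now on, write $\chi = \alpha \xi$.

\br
Suppose first that $e \neq 1$. From $e^\perp \chi = 0$ we get $e^\perp \otimes [\alpha] = 0$, so $\chi \in L$. Since $e^\perp \eta = 0$ and $e^\perp \xi' \neq 0$, in fact $\chi \in \mf{C} \eta$. Hence $z' \eta \in \mf{C} \eta$. In the quotient, this gives $e \otimes [x'(1 + a_0)] = 0$, so $x' \in \Span(1, x)$. Subtracting from $z'$ suitable multiples of $z$ and $e$, we obtain an element $\beta \in eBe$ with $\beta \eta = 0$. Then $\beta (1 + b_0) = 0$, and so $\beta = 0$. Thus $z' \in \Span(e, z)$.

\br
Now suppose that $e = 1$. In the quotient, \eqref{Local-solution} reads
\[
1 \otimes [(s - x) \alpha - x'(1 + a_0)] = y \otimes [\alpha].
\]
Since $y$ is not a scalar, $[\alpha] = 0$, and $\chi \in L$. We show that $z' \eta \in L$. This is clear if $z \xi \in L$, since then $L$ is invariant under $z$. Otherwise, take two different points $s_1, s_2$ satisfying \eqref{Good-s}, with solutions $\chi_j = \gamma_j \eta + \delta_j \xi$. Reducing the equality
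\[
(s_1 - z) \chi_1 = (s_2 - z) \chi_2
\]
modulo $L$ gives $\delta_1 = \delta_2$. Reducing it modulo $\mf{C}\eta$ then gives $\delta_1 = 0$, so that $z' \eta \in \mf{C} \eta$.

\br
In either case $z' \eta \in L$, and so $[x'(1 + a_0)] = 0$. By \eqref{Affine}, $x' \in \Span(1, x)$ and $y'(1 + b_0) \xi' \in L$. The last relation means that $y'(1 + b_0) \in \Span(1, b_0)$, that is, $y' \in \Span(1, y)$.
\end{proof}

\noindent
For the last two parts, let $D \subset Q \subset pMp$, and let $\Psi \neq 0$ be a $Q$-central functional on a $C^\ast$-algebra containing $M$ and a splitting. Put $\norm{w}_\Psi = \Psi(w^\ast w)^{1/2}$. By normality, $\mc{A}$ is dense in $M$ for this seminorm.

\br
For $w \in M$ and $\lambda = s\pm$, define
\[
\Gamma_\pm(w)(s) = \bigl(c_s \bar{F}_\lambda\bigr)^{-1} \bigl(\bar\omega_{1,\lambda}\, \widehat{w}(s) - \widehat{xw}(s)\bigr),
\qquad
\norm{w}_\Gamma^2 = \int \max_\pm \abs{\Gamma_\pm(w)}^2 \,dm_\Psi.
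\]
Since $\xi_\lambda = (c_s F_\lambda)^{-1} (\omega_{1,\lambda} - x) \eta_\lambda$, for $w \in \mc{A}$ we have almost everywhere
\[
\Gamma_\pm(w)(s) = \ip{w \eta_\lambda}{\xi_\lambda}, \qquad \text{and so} \qquad \abs{\Gamma_\pm(w)}^2 \leq \widehat{w^\ast w}.
\]
The inequality extends to all $w \in M$, by Kaplansky's density theorem and passage to almost everywhere convergent subsequences. By \eqref{Expectation}, $\norm{w}_\Gamma \leq \norm{w}_\Psi$.

\begin{Lemma}
\label{Lemma:Key}
Every unitary $w \in Q$ satisfies $\norm{w}_\Gamma^2 \geq \int c_s^2 \,dm_\Psi(s)$.
\end{Lemma}

\begin{proof}
For each $n$, the unit vectors $u_\lambda^n \in W_n$ form a separable set, since $u$ is a continuous function of $(\omega_1, \omega_2)$. By dominated convergence, finitely many of them span a space $V_n$ with
\[
\int \max_\pm \dist(u_{s\pm}^n, V_n)^2 \,dm_\Psi(s) < \frac{1}{n}.
\]
Choose an orthonormal basis $\set{h_j}$ of $V_n$, and put $\Pi_n = \sum_j h_j P h_j^\ast \in \mc{T}$. By \eqref{Inner}, $\Pi_n$ is a projection, $\Pi_n \leq P$, and in $K_\lambda$,
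\begin{equation}
\label{Pi}
\norm{\Pi_n h \xi_\lambda} = \norm{\mathrm{proj}_{V_n} (h u_\lambda^{n-k})}_2 \qquad (h \in W_k, \ k \leq n).
\end{equation}
For $k = 0$, this gives $\phi_\lambda(\Pi_n) = c_s^2 (1 - \dist(u_\lambda^n, V_n)^2)$. So by \eqref{Min-max},
\begin{equation}
\label{Lower}
\liminf_n \Psi(\Pi_n) \geq \int c_s^2 \,dm_\Psi(s).
\end{equation}

\br
On the other hand, $V_n$ consists of symmetric tensors in $W_1^{\otimes n}$. So the square of \eqref{Pi} is at most
\[
\frac{1}{n!} \sum_{\sigma \in S_n} \ip{\sigma g}{g}, \qquad g = h \otimes u_\lambda^{\otimes (n-k)},
\]
where $\sigma$ permutes the tensor factors. As $n \rightarrow \infty$, the proportion of permutations which take $\set{1, \ldots, k}$ to a disjoint set tends to one. Each such permutation contributes $\abs{\ip{h}{u_\lambda^k}}^2 = \abs{\ip{h \xi_\lambda}{\xi_\lambda}}^2$, and all the terms are bounded by $\norm{h}_2^2$. The vectors $h \xi_\lambda$ are dense in $P K_\lambda$, so
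\[
\limsup_n \norm{\Pi_n v} \leq \abs{\ip{v}{\xi_\lambda}} \qquad (v \in K_\lambda).
\]
By \eqref{Min-max} and Fatou's lemma, for $w \in \mc{A}$,
\[
\limsup_n \Psi(w^\ast \Pi_n w)^{1/2} \leq \norm{w}_\Gamma.
\]
Both sides are seminorms on $M$ dominated by $\norm{w}_\Psi$, so the inequality holds for all $w \in M$. If $w$ is a unitary of $Q$, then $\Psi(w^\ast \Pi_n w) = \Psi(\Pi_n)$, and \eqref{Lower} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Single}(c)]
A corner of a $\mathrm{II}_1$ factor has no non-zero homomorphism into an abelian algebra. So by (F2), applied in $pMp$, there is a sequence of unitaries $w_k \in Q$ such that $\widehat{w_k}$ and $\widehat{x w_k}$ tend to zero in $L^2(U, m)$. Passing to a subsequence, we may assume that they tend to zero almost everywhere. So do the functions $\Gamma_\pm(w_k)$, which are bounded by one. Hence $\norm{w_k}_\Gamma \rightarrow 0$. Since $c_s > 0$ and $m_\Psi \neq 0$, this contradicts Lemma~\ref{Lemma:Key}.
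\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Single}(d)]
We first show that the map $\lambda \mapsto u_\lambda$ is injective. If $u_\lambda = u_{\lambda'}$, then $a_{\lambda'} = \kappa a_\lambda$ and $b_{\lambda'} = \kappa^{-1} b_\lambda$ for a scalar $\kappa$. If $e \neq 1$, then $\kappa = 1$ because $b e^\perp = - e^\perp$.

\br
If $e = 1$, one of $x, y$ has at least three points in its spectrum; say $x$ does. Then $1$, $(\omega - x)^{-1}$, and $(\omega' - x)^{-1}$ are linearly independent whenever $\omega \neq \omega'$. So $\omega_{1,\lambda} = \omega_{1,\lambda'}$, and again $\kappa = 1$. Finally, $a_\lambda$ determines $F_\lambda$ and $\omega_{1,\lambda}$, and then $b_\lambda$ determines $\omega_{2,\lambda}$. By \eqref{Subordination}, these determine $\lambda$.

\br
It now follows from Lemmas~\ref{Lemma:Fixed}(b) and \ref{Lemma:Eigenvectors} that the only eigenvectors of $z$ in $eK_\lambda$ with an eigenvalue in $U$ are the multiples of $\eta_\lambda$. So for $w \in \mc{A}$ and $\lambda = s\pm$,
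\[
w \eta_\lambda = \phi_s(w) \eta_\lambda + v_\lambda + \chf{U}(z)^\perp w \eta_\lambda,
\]
where the spectral measure of $z$ at $v_\lambda$ has no atoms. Put $g_\theta = \exp(i \theta z) \in \mc{A}$. Then
\[
\abs{\ip{g_\theta w \eta_\lambda}{\xi_\lambda}} \leq c_s \abs{\phi_s(w)} + \abs{\ip{g_\theta v_\lambda}{\xi_\lambda}} + \norm{\chf{U}(z)^\perp w \eta_\lambda}.
\]
The first and third terms on the right do not depend on the sign in $\lambda$. The second is bounded by $\norm{w}$, and by Wiener's theorem its mean square over $0 \leq \theta \leq \Theta$ tends to zero as $\Theta \rightarrow \infty$.

\br
Now let $D \subset Q \subset pMp$ be amenable. By injectivity, the conditional expectation $w \mapsto E_Q(pwp)$ extends from $M$ to a completely positive map $\mc{E}$ of all bounded operators on $L^2(M)$ into $Q$. This map is $Q$-bimodular. So $\Psi = \tau \circ \mc{E}$ is $Q$-central, and $m_\Psi$ is the restriction of $m$ to $U$. By Minkowski's inequality, dominated convergence, and \eqref{Spectral}, for $w \in \mc{A}$ we get
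\[
\limsup_{\Theta \rightarrow \infty} \left( \frac{1}{\Theta} \int_0^\Theta \norm{g_\theta w}_\Gamma^2 \,d\theta \right)^{1/2}
\leq \left( \int c_s^2 \abs{\widehat{w}(s)}^2 \,dm_\Psi(s) \right)^{1/2} + \norm{p^\perp w}_\Psi.
\]
All three terms are seminorms dominated by $\norm{w}_\Psi$, so this inequality holds for all $w \in M$.

\br
Let $w$ be a unitary of $Q$. Then $p^\perp w = 0$, and each $g_\theta w$ is also a unitary of $Q$. By Lemma~\ref{Lemma:Key},
\[
\int c_s^2 \,dm_\Psi(s) \leq \int c_s^2 \abs{\widehat{w}(s)}^2 \,dm_\Psi(s).
\]
Since $\abs{\widehat{w}} \leq 1$, it follows that $\abs{\widehat{w}} = 1$ almost everywhere. Thus $\norm{E_D(w)}_2 = \norm{w}_2$, and $w \in D$. Therefore $Q = D$.
\end{proof}

\end{document}
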